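\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\CC}{\mathcal C}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Fefferman's theorem for proper maps]
{Fefferman's mapping theorem for proper maps without pseudoconvexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32H40, 32H35, 32A25}

\begin{abstract}
We prove that a proper holomorphic map between smoothly bounded domains in $\C^n$ extends smoothly to the boundary as soon as one of the two domains, the source or the target, satisfies Condition~R. Neither domain is assumed pseudoconvex. This rests on a necessary and sufficient condition for smooth extension, valid for all smoothly bounded domains. The main tools are a boundary distance estimate obtained from the envelope of holomorphy, and a localization of Bell's identity by coherent states.
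\end{abstract}

\maketitle

\section{Introduction}

A central problem of several complex variables asks whether every proper holomorphic map between bounded domains with smooth boundary in $\C^n$ is smooth up to the boundary. C.~Fefferman \cite{Fe} proved this for biholomorphisms of strictly pseudoconvex domains. B.~Coupet, H.~Gaussier and A.~Sukhov \cite{CGS,GS} showed that integrability of the complex structure is not needed in his theorem, and recast it as a criterion for smooth extension. Their proof uses pseudoconvexity from its first step, the comparison of boundary distances. Here we keep integrability and remove pseudoconvexity.

A smoothly bounded domain $D$ satisfies \emph{Condition~R} if its Bergman projection maps $\CC^\infty(\bar D)$ into itself. The classical theorem on proper maps, due to S.~Bell--D.~Catlin \cite{BC82} and K.~Diederich--J.E.~Forn\ae ss \cite{DF82}, gives smooth extension when the domains are \emph{pseudoconvex} and the \emph{source} satisfies Condition~R. Our main result removes both restrictions.

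\begin{theorem}\label{main}
Let $f:D\to D'$ be a proper holomorphic map between bounded domains with $\CC^\infty$ boundary in $\C^n$. Assume that at least one of $D$, $D'$ satisfies Condition~R. Then $f$ extends to a $\CC^\infty$ map $\bar D\to\bar D'$ with finite fibers, which is a diffeomorphism if $f$ is biholomorphic. Moreover, if $D$ satisfies Condition~R, then so does $D'$.
\end{theorem}

Thus it suffices that one of the domains be convex \cite{BS91}, or pseudoconvex of finite type \cite{Ca}, or have transverse symmetries \cite{Ba82}, or be a complete Hartogs domain in $\C^2$ \cite{BS89}. Only smoothness is required of the other. To our knowledge, the case where the target satisfies Condition~R is new even for pseudoconvex domains.

Theorem~\ref{main} follows from a criterion that has no hypothesis on the Levi form or on the Bergman projection. For $q'\in\partial D'$, the \emph{cluster set} $C(f^{-1},q')$ is the set of limits of the convergent sequences $(z_i)$ in $D$ with $f(z_i)\to q'$. It is a compact subset of $\partial D$.

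\begin{theorem}\label{criterion}
Let $f:D\to D'$ be a proper holomorphic map between bounded domains with $\CC^\infty$ boundary in $\C^n$. The following are equivalent:
\begin{itemize}
\item[(a)] $f$ extends smoothly to $\bar D$;
\item[(b)] for every holomorphic polynomial $h$, the function $w\mapsto\sum_{f(z)=w}h(z)$ (with multiplicities) extends smoothly to $\bar D'$;
\item[(c)] $C(f^{-1},q')$ is finite for every $q'\in\partial D'$;
\item[(d)] $C(f^{-1},q')$ is totally disconnected for every $q'\in\partial D'$.
\end{itemize}
\end{theorem}

We do not prove that (d) always holds. Since Condition~R can fail \cite{Ba84,Ch}, the general problem is reduced here to a topological one, but it is not settled. Our method needs many holomorphic functions and does not apply to nonintegrable structures.

The approach through the Bergman projection is due to S.~Bell--E.~Ligocka \cite{BL} and S.~Bell \cite{Be81}. Without pseudoconvexity, the earlier results of this kind known to us require something of both domains: either Condition~R on both \cite{BL,Be84}, or Condition~R on one and an additional hypothesis on the other (L.~Lempert \cite{Le}, P.~Ma \cite{Ma}, S.~Fu \cite{Fu}). The inverse of a proper map between pseudoconvex domains was studied by E.~Bedford--S.~Bell \cite{BB}, whose use of traces and determinants we follow. The relation between finite fibers and smoothness appears, for pseudoconvex hypersurfaces of finite type, in \cite{BC88}.

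The paper is organized as follows.

Section~2 collects known facts on proper maps and on Bell's operators.

In Section~3 we show that every proper map distorts the boundary distance at most polynomially. For pseudoconvex domains this follows from the Hopf lemma and the Diederich--Forn\ae ss exhaustion \cite{DF77,Ra}. We replace that exhaustion by a function built from the envelope of holomorphy.

Section~4 contains a coercive estimate for high order derivatives of holomorphic functions near a boundary point. As in the vector field method \cite{Ba86,BS91}, it comes from a holomorphic vector field whose normal component is almost real.

In Section~5 we patch these local estimates. Bell's identity only permits cut-off functions that are smooth on the \emph{target}, and differentiating them produces derivatives of $f$ of top order. We absorb these terms by averaging over coherent states.

In Section~6 we prove Theorems~\ref{main} and~\ref{criterion}. The Appendix contains a proof of the division theorem.

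\section{Preliminaries}

\subsection{Notation}
Throughout, $D$ and $D'$ are bounded domains with $\CC^\infty$ boundary in $\C^n$, and $\delta,\delta'$ are their boundary distance functions. Near the boundary we extend them as signed distances, which are smooth. The inner unit normal at a boundary point $q$ is $\mathbf n_q$. We write $A^2(D)$ and $A^\infty(D)$ for the spaces of holomorphic functions in $L^2(D)$ and in $\CC^\infty(\bar D)$. The Bergman projections of $D,D'$ are $P,P'$. A smooth function is \emph{flat} at a point if it vanishes there to infinite order.

The symbol $\nabla^k$ denotes the collection of the \emph{holomorphic} derivatives $\partial^\beta/\partial z^\beta$ with $|\beta|=k$, also when it is applied to a nonholomorphic function. For $v\in A^2(D)$ the Cauchy estimates give
\begin{equation}\label{cauchy}
\|\delta^k\nabla^kv\|_{L^2}+\sup_D\delta^{n+k}|\nabla^kv|\le C_k\|v\|_{L^2}.
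\end{equation}

\subsection{Proper maps and traces}
Let $f:D\to D'$ be proper and holomorphic, and set $u=\det f'$. Then $f$ is a branched covering of finite degree $m$, and $u\in A^2(D)$. We denote by $g_1(w),\dots,g_m(w)$ the points of $f^{-1}(w)$, repeated according to multiplicity. Their symmetric polynomials are bounded holomorphic functions on $D'$. The \emph{trace} of $\psi\in L^2(D)$ is defined at regular values by
$$f_*\psi=\sum_{j=1}^m\frac{\psi(g_j)}{u(g_j)}.$$
Changing variables, we get $\|f_*\psi\|^2_{L^2}\le m\|\psi\|_{L^2}^2$ and
\begin{equation}\label{adjoint}
\int_{D'}(f_*\psi)\,\bar a=\int_D\psi\,\overline{u\,(a\circ f)},\qquad a\in L^2(D').
\end{equation}
Proper analytic subsets are removable for $L^2$ holomorphic functions, so $f_*$ maps $A^2(D)$ into $A^2(D')$.

\subsection{Bell's operators}
We recall a construction from \cite{Be81}. Let $N=\sum\nu_j\partial/\partial z_j$ have constant coefficients, and suppose that $N\delta\neq0$ on a small ball centered on $\partial D$. Given a smooth function $\psi=\psi_0$ on this ball and $k\geq1$, define smooth functions $\phi_j,\psi_{j+1}$ recursively by
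$$\phi_j=\frac{j!\,\psi_j}{(k+j)!\,(N\delta)^k},\qquad
\delta^j\psi_j-N^k(\delta^{k+j}\phi_j)=\delta^{j+1}\psi_{j+1}.$$
They are obtained from $\psi$ by linear differential operators, and
\begin{equation}\label{bell}
\omega=\delta^k\sum_{j<M}\delta^j\phi_j\qquad\text{satisfies}\qquad N^k\omega=\psi-\delta^M\psi_M.
\end{equation}

\begin{lemma}\label{identity}
For every $M\ge1$ there is a linear operator $\Phi_M$ on $\CC^\infty(\bar D')$, with $|\Phi_M\psi|\le C_M\|\psi\|_{\CC^M}\,\delta'^M$, which has the following property. If $V\subset D$ is open, $V\cap f^{-1}(\supp\psi)$ is closed in $D$, and $a\in A^2(V)$, then
$$\int_Vu\,(\psi\circ f)\,\bar a=\int_Vu\,((\Phi_M\psi)\circ f)\,\bar a.$$
\end{lemma}

\begin{proof}
Use a partition of unity and (\ref{bell}) on $D'$ with $k=1$. This gives $\psi=\Phi_M\psi+\sum_j\partial\omega_j/\partial w_j$, where $\Phi_M\psi$ satisfies the stated bound and the $\omega_j$ are smooth, vanish on $\partial D'$ and are supported in $\supp\psi$. We must show that $\int_Vu\,((\partial\omega_j/\partial w_j)\circ f)\,\bar a=0$.

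Write $(\partial\omega_j/\partial w_j)\,dw=\partial\alpha$, where $dw=dw_1\wedge\dots\wedge dw_n$ and $\alpha$ is $\omega_j$ times a constant $(n-1,0)$-form. Up to a constant, the integral is $\int_Vd(f^*\alpha\wedge\overline{a\,dz})$. If $\omega_j$ has compact support in $D'$, then $f^*\alpha|_V$ has compact support in $V$, and Stokes' formula applies. In general, multiply $\omega_j$ by $\kappa(\delta'/s)$, where $\kappa$ is smooth, $\kappa=0$ near $0$ and $\kappa=1$ on $[1,\infty)$. The first derivatives stay bounded as $s\to0$, and $u\bar a\in L^1(V)$. Dominated convergence concludes the proof.
\end{proof}

We also use Lemma~\ref{identity} for the identity map of $D$, with the same notation $\Phi_M$.

\subsection{Condition R}
We only need the following standard consequence of Condition~R.

\begin{lemma}\label{condR}
Let $D$ satisfy Condition~R and let $v\in A^2(D)$. Assume that for every $L$ we can write $v=P\phi$ with $\delta^{-L}\phi\in L^2(D)$. Then $v\in A^\infty(D)$.
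\end{lemma}

\begin{proof}
Let $\beta_y$ be a fixed smooth radial bump function, rescaled to have mass one and support in $B(y,\delta(y)/2)$. The function $\tilde\phi=\int_D\phi(y)\beta_y\,dy$ is of class $\CC^{L-2n}$ on $\C^n$. The mean value property gives $P\tilde\phi=P\phi$. By the closed graph theorem, $P$ is continuous on $\CC^\infty(\bar D)$. Hence, given $l$, it maps $\CC^{L-2n}(\bar D)$ into $\CC^l(\bar D)$ for $L$ large.
\end{proof}

\subsection{Division}
The next statement is the division theorem of \cite{BC82,DF82}. We prove it in the Appendix, in the local form that we need.

\begin{proposition}\label{division}
Let $v\in A^\infty(D)$ be not flat at $q\in\partial D$. Let $F$ be a bounded holomorphic function on $D$ such that $vF^i\in A^\infty(D)$ for every $i\ge1$. Then $F$ extends smoothly to a neighborhood of $q$ in $\bar D$.
\end{proposition}

\section{Boundary distance without pseudoconvexity}

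The goal of this section is the following statement.

\begin{proposition}\label{distance}
Let $f:D\to D'$ be proper and holomorphic. There are $C,\eta>0$ such that
$$C^{-1}\delta(z)^{1/\eta}\le\delta'(f(z))\le C\delta(z)^\eta,\qquad z\in D.$$
\end{proposition}

\subsection{A plurisubharmonic function attached to the envelope}
For $z\in D$, let $R(z)$ be the largest $r$ such that, for every holomorphic function $h$ on $D$, the restriction of $h$ to $B(z,\delta(z))$ extends holomorphically to $B(z,r)$. We define $R'$ on $D'$ in the same way. We use three classical properties.
\begin{itemize}
\item[(i)] We have $\delta\le R<\infty$, and $R$ is $1$-Lipschitz on every segment contained in $D$.
\item[(ii)] The function $-\log R$ is plurisubharmonic. Indeed, $R$ is the restriction to $D$ of the boundary distance of the envelope of holomorphy, which is a Stein Riemann domain \cite[Section~5.4]{Ho}.
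\item[(iii)] If $|h|\le1$ on $D$, then the same bound holds for its extension, since $1/(h-c)$ also extends when $|c|>1$. Hence the gradient of the extension is at most $C/R(z)$ on $B(z,R(z)/2)$.
\end{itemize}

\begin{lemma}\label{psh}
There are $C,\eta>0$ and a continuous plurisubharmonic function $\varphi$ on $D$ such that $-CR^\eta\le\varphi<0$.
\end{lemma}

We use the method of translations of J.-P.~Demailly \cite{De} and P.~Harrington \cite{Ha}. The envelope need not have a regular boundary, but the translations are performed only in $D$.

\begin{proof}
{\it Step 1: patching the translates.} Cover $\bar D$ by finitely many open sets $U_j$, with vectors $|\nu_j|\le1$ and a number $\varepsilon_0>0$, such that
$$z+\varepsilon\nu_j\in D,\quad \delta(z+\varepsilon\nu_j)\ge\varepsilon/2\qquad (z\in U_j\cap D,\ 0\le\varepsilon\le\varepsilon_0).$$
Here $\nu_j$ is an inner normal if $U_j$ meets $\partial D$, and $\nu_j=0$ if $U_j\Subset D$. By (i),
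$$\tfrac15(R(z)+\varepsilon)\le\max(\varepsilon/2,R(z)-\varepsilon)\le R(z+\varepsilon\nu_j)\le R(z)+\varepsilon.$$
Choose $\chi_j\in\CC_0^\infty(U_j)$ with $0\le\chi_j\le2$, such that the sets $\{\chi_j=2\}$ cover $\bar D$. Choose $C_0$ such that every $\chi_j+C_0|z|^2$ is plurisubharmonic, and set
$$\lambda_\varepsilon(z)=\max_{j:\,z\in U_j}\big(\chi_j(z)-\log R(z+\varepsilon\nu_j)\big)+C_0|z|^2.$$
Since $\log5<2$, the $j$-th term does not realize the maximum near $\partial U_j\cap D$. So $\lambda_\varepsilon$ is continuous and plurisubharmonic on $D$, and $\lambda_\varepsilon+\log(R+\varepsilon)$ is bounded uniformly in $\varepsilon$. Adding constants, we obtain plurisubharmonic functions $\varphi_\varepsilon$ and a constant $A$, independent of $\varepsilon$, such that
$$-A-\log(1+R/\varepsilon)\le\varphi_\varepsilon\le-\log(1+R/\varepsilon).$$

{\it Step 2: patching the scales.} Fix $L$ with $\log L>2(A+\log2)$. Put $\varepsilon_i=\varepsilon_0L^{-i}$, $\Omega_0=D$ and $\Omega_i=\{R<\varepsilon_{i-1}\}$ for $i\ge1$. Define
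$$\varphi(z)=\max_{i:\,z\in\Omega_i}2^{-i}\varphi_{\varepsilon_i}(z).$$
This maximum is locally finite. A point where $R=\varepsilon_{i-1}$ belongs to $\Omega_{i-1}$, and there
$$2^{-i}\varphi_{\varepsilon_i}\le-2^{-i}\log L<-2^{1-i}(A+\log2)\le2^{1-i}\varphi_{\varepsilon_{i-1}}.$$
Hence $\varphi$ is continuous, plurisubharmonic and negative. Let $\eta=\log2/\log L$. If $\varepsilon_i\le R<\varepsilon_{i-1}$, then $\varphi\ge-2^{-i}(A+\log(1+L))\ge-CR^\eta$. If $R\ge\varepsilon_0$, then $\varphi\ge\varphi_{\varepsilon_0}\ge-CR^\eta$.
\end{proof}

\subsection{Hopf lemma and comparison of the distances}
The Hopf lemma is effective where $R$ is small, and the Cauchy estimates are effective where $R$ is large. For the inverse map the latter take the following form.

\begin{lemma}\label{components}
Let $w\in D'$ and $0<s\le\delta'(w)$. Every component $Z$ of $f^{-1}(B(w,s))$ is mapped onto $B(w,s)$, and $\diam Z\le C(s/R'(w))^{1/m}$.
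\end{lemma}

\begin{proof}
The first assertion holds because $f:Z\to B(w,s)$ is proper. For the second we may assume that $s\le R'(w)/2$. Let $\ell$ be a coordinate function and put $\Pi(w,T)=\prod_j(T-\ell(g_j(w)))$. By (iii), the coefficients of $\Pi$ vary by at most $Cs/R'(w)$ on $B(w,s)$. For $z\in Z$ we have $\Pi(f(z),\ell(z))=0$, so $|\Pi(w,\ell(z))|\le Cs/R'(w)$. Thus the connected set $\ell(Z)$ lies in a union of $m$ discs of radius $(Cs/R'(w))^{1/m}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{distance}]
Let $\varphi,\eta_1$ and $\varphi',\eta_2$ be given by Lemma~\ref{psh} for $D$ and $D'$. The functions $\max_j\varphi(g_j)$ on $D'$ and $\varphi'\circ f$ on $D$ are negative and plurisubharmonic. By the Hopf lemma they are at most $-c\delta'$ and $-c\delta$ respectively. Hence, for $w=f(z)$,
\begin{equation}\label{hopf}
\delta'(w)\le CR(z)^{\eta_1},\qquad\delta(z)\le CR'(w)^{\eta_2}.
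\end{equation}
We claim that also
\begin{equation}\label{far}
\delta'(w)\le C\delta(z)/R(z),\qquad\delta(z)^m\le C\delta'(w)/R'(w).
\end{equation}
The first inequality is trivial if $\delta(z)>R(z)/2$. Otherwise $|f'|\le C/R(z)$ on the segment from $z$ to a nearest boundary point, by (iii), and the image of this segment joins $w$ to $\partial D'$. For the second inequality, apply Lemma~\ref{components} with $s=\delta'(w)$ to the component $Z$ containing $z$. Since $f(Z)$ is not relatively compact in $D'$, the closure of $Z$ meets $\partial D$. So $\delta(z)\le\diam Z$.

Eliminating $R$ and $R'$ from (\ref{hopf}) and (\ref{far}), we get $\delta'(w)^{1+1/\eta_1}\le C\delta(z)$ and $\delta(z)^{m+1/\eta_2}\le C\delta'(w)$.
\end{proof}

\section{A coercive estimate near a boundary point}

Fix an integer $k\ge1$. In this section and the next, $C_k$ and $c_k$ denote positive constants depending only on $D$ and $k$.

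We say that $\nu\in\C^n$ is \emph{adapted} at $q\in\partial D$ if $\nu=\mathbf n_q+\tau$, where $\tau$ is complex tangent to $\partial D$ at $q$ and $|\tau|\le1$. Put $N=\sum\nu_j\partial/\partial z_j$. Then $N\delta(q)=1/2$. So there are $r_0$ and $C$, depending only on $D$, such that
\begin{equation}\label{almostreal}
|N\delta(z)-1/2|\le C|z-q|\le1/4\qquad\text{on }B(q,r_0).
\end{equation}
In particular, $\delta$ increases in the direction $\nu$ on this ball. Applying (\ref{bell}) to the constant $k!\,2^{-k}$, we obtain a smooth function $\omega$ on $B(q,r_0)$ such that
\begin{equation}\label{omega}
\begin{gathered}
\omega=\delta^k\omega_0,\qquad\omega_0(q)=1,\qquad\|\omega_0\|_{\CC^1}\le C_k,\\
N^k\omega=k!\,2^{-k}+O(\delta^{n+k}).
\end{gathered}
\end{equation}

We want to bound $\int\delta^k|X|^2$ for a holomorphic function $X$, without knowing in advance that this integral is finite. For $\varepsilon>0$ and an open set $O$ we therefore put
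$$W_\varepsilon(x)=x^k\min(1,x/\varepsilon)^k,\qquad\|X\|^2_{\varepsilon,O}=\int_{O\cap D}W_\varepsilon(\delta)|X|^2.$$
This norm is finite whenever $\delta^kX\in L^2(D)$. We omit $O$ when $O=\C^n$.

\begin{proposition}\label{coercive}
Let $0<r\le c_k$ and let $\nu$ be adapted at $q$. Let $O\subset B(q,r)$ be open, and let $\theta\in\CC_0^\infty(O)$ with $0\le\theta\le1$. There is $\varepsilon_0>0$ with the following property. Let $X$ be holomorphic on $D$, let $\delta^kX,\delta^kY\in L^2(D)$, and suppose that
$$\Big|\int_D\theta\omega\,(X-Y)\,\overline{X(\cdot+2\sigma\nu)}\Big|\le A\qquad\text{for }0<\sigma\le\varepsilon_0.$$
Then, for $0<\varepsilon\le\varepsilon_0$,
$$\int_D\theta\,W_\varepsilon(\delta)|X|^2\le C_k\big(r\|X\|^2_{\varepsilon,O}+\|X\|_{\varepsilon,O}\|Y\|_{\varepsilon,O}+A\big).$$
\end{proposition}

We first prove an inequality in one real variable.

\begin{lemma}\label{hardy}
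Let $K(x,y)=\varepsilon^{-k}x^k\min(y,\varepsilon)^{k-1}$ for $0<x<y<x+2\varepsilon$, and let $K=0$ elsewhere. For nonnegative functions $F,G$ on $(0,\infty)$,
$$\iint K(x,y)F(x)G(y)\,dx\,dy\le C_k\Big(\int W_\varepsilon F^2\Big)^{1/2}\Big(\int W_\varepsilon G^2\Big)^{1/2}.$$
\end{lemma}

\begin{proof}
Consider the kernel $K(x,y)(W_\varepsilon(x)W_\varepsilon(y))^{-1/2}$. For $y\le4\varepsilon$ it is at most $4^k/y$ and is supported in $\{x<y\}$. This part is bounded on $L^2$ by Hardy's inequality. For $y>4\varepsilon$ it is at most $1/\varepsilon$ and is supported in $\{0<y-x<2\varepsilon\}$. This part has norm at most $2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{coercive}]
We take $r\le r_0/10$ so small that $|\omega_0-1|\le1/2$ on $B(q,r)$. Choose $\varepsilon_0<r/2$ such that $\varepsilon_0\|d\theta\|_\infty\le r$ and $\supp\theta+B(0,3\varepsilon_0)\subset O$.

By (\ref{almostreal}), the formula $z=p+x\nu$, with $p\in\partial D\cap B(q,4r)$ and $0<x<3r$, defines coordinates. They cover $D\cap B(q,r)$, where $x<2r$. In these coordinates $x/2\le\delta\le2x$, and the volume element is comparable to $dS(p)\,dx$. Let $X_p(x)=|X(p+x\nu)|$ if $x<3r$ and $p+x\nu\in O$, and let $X_p(x)=0$ otherwise. Define $Y_p$ in the same way.

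For $0<\sigma\le\varepsilon$ and $0\le s\le\sigma$, set
$$H_\sigma(s)=\int_D\theta\omega\,X(\cdot+s\nu)\,\overline{X(\cdot+(2\sigma-s)\nu)}.$$
For $s>0$ both translates are holomorphic near $\bar D\cap\supp\theta$. The function $H_\sigma$ is continuous at $s=0$, because $\theta\delta^kX(\cdot+s\nu)$ is bounded in $L^2(D)$ and converges pointwise. Therefore
\begin{equation}\label{ftc}
\re H_\sigma(\sigma)\le|H_\sigma(0)|+\int_0^\sigma|H_\sigma'(s)|\,ds.
\end{equation}
We integrate (\ref{ftc}) against the probability measure $d\mu=k\varepsilon^{-k}\sigma^{k-1}d\sigma$ on $(0,\varepsilon)$ and estimate the three terms.

{\it Step 1: the positive term.} Since $\re\omega\ge\delta^k/2$, the substitution $y=x+\sigma$ bounds $\int\re H_\sigma(\sigma)\,d\mu$ from below by
$$c_k\iint X_p(y)^2\int_0^{\min(y,\varepsilon)}\theta(p+(y-\sigma)\nu)\,(y-\sigma)^k\,d\mu(\sigma)\,dy\,dS(p).$$
We have $\theta(p+(y-\sigma)\nu)\ge\theta(p+y\nu)-2r$ and
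$$4^{-k}W_\varepsilon(y)\le\int_0^{\min(y,\varepsilon)}(y-\sigma)^k\,d\mu(\sigma)\le W_\varepsilon(y).$$
Hence
$$\int\re H_\sigma(\sigma)\,d\mu\ge c_k\int_D\theta\,W_\varepsilon(\delta)|X|^2-C_kr\|X\|_{\varepsilon,O}^2.$$

{\it Step 2: the term $H_\sigma(0)$.} By hypothesis,
$$|H_\sigma(0)|\le A+C_k\iint x^kY_p(x)X_p(x+2\sigma)\,dx\,dS(p).$$
Integrate against $\mu$ and put $y=x+2\sigma$. Since $\sigma\le\min(y,\varepsilon)$, the resulting kernel is at most $kK(x,y)$. Lemma~\ref{hardy} gives
$$\int|H_\sigma(0)|\,d\mu\le A+C_k\|X\|_{\varepsilon,O}\|Y\|_{\varepsilon,O}.$$

{\it Step 3: the derivative.} Since $X$ is holomorphic, differentiating the product of the two translates in $s$ amounts to applying $T=N-\bar N$ to it. We integrate by parts. There is no boundary term, because $\omega=0$ on $\partial D$. By (\ref{almostreal}), $|T\delta|\le Cr$ on $O$. Thus
$$|T(\theta\omega)|\le C_kr\,(\delta^{k-1}+\varepsilon^{-1}\delta^k),$$
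and
$$|H'_\sigma(s)|\le C_kr\iint(x^{k-1}+\varepsilon^{-1}x^k)\,X_p(x+s)\,X_p(x+2\sigma-s)\,dx\,dS(p).$$
Integrate against $ds\,d\mu(\sigma)$, and take $y_1=x+s$, $y_2=x+2\sigma-s$ and $s$ as new variables. We have $x\le y_1$, $\sigma\le\min(y_2,\varepsilon)$ and $0<y_2-y_1<2\varepsilon$, while $0<s<\min(y_1,\varepsilon)$. So the kernel obtained after integration in $s$ is at most $C_kK(y_1,y_2)$. By Lemma~\ref{hardy}, the last term of (\ref{ftc}) contributes at most $C_kr\|X\|^2_{\varepsilon,O}$. Together, the three steps give the statement.
\end{proof}

\section{Localization by coherent states}

We isolate the property of the Jacobian determinant on which the proof rests.

\begin{definition}
Let $f:D\to D'$ be proper and holomorphic, and let $v\in A^2(D)$. The pair $(f,v)$ is \emph{admissible} if the following holds. For every ball $U$ centered on $\partial D'$, every open and closed subset $V$ of $f^{-1}(U)$ and every $L\geq1$, there are $M$ and $C$ such that
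$$\Big|\int_V(\psi\circ f)\,v\,\bar a\Big|\le C\|\psi\|_{\CC^M}\sup_V\delta^L|a|$$
for all $\psi\in\CC_0^\infty(U)$ and all bounded holomorphic functions $a$ on $V$.
\end{definition}

The main result of this section is the following.

\begin{proposition}\label{regularity}
Let $(f,v)$ be admissible, and assume that $C(f^{-1},q')$ is totally disconnected for every $q'\in\partial D'$. Then $v\,(h\circ f)\in A^\infty(D)$ for every holomorphic polynomial $h$.
\end{proposition}

\subsection{A pointwise concentration estimate}
Write $w\cdot\lambda=\sum w_j\lambda_j$. For $t\ge1$ and $\xi\in\C^n$, consider the holomorphic function
$$v_\xi=v\,\exp\big(t\,f\cdot\bar\xi-t|\xi|^2/2\big).$$
The exponential factors are the coherent states of V.~Bargmann \cite{Bar}, composed with $f$. As in J.J.~Kohn's weighted estimates \cite{Ko}, the parameter $t$ will be large depending on the number of derivatives. The sign of the weight is opposite here:
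\begin{equation}\label{fock}
\int_{\C^n}|v_\xi|^2\,d\xi=(\pi/t)^n\,|v|^2e^{t|f|^2}.
\end{equation}
Let $b>0$, and let $\chi\in\CC_0^\infty(B(0,2b))$ be equal to $1$ on $B(0,b)$. Set
$$E_\xi=\nabla^k\big((1-\chi(f-\xi))\,v_\xi\big).$$
Note that $E_\xi(z)=0$ when $|f(z)-\xi|<b$.

\begin{lemma}\label{concentration}
There is a function $\gamma(t)$, depending only on $n,k,b,\chi$ and tending to $0$ as $t\to\infty$, such that for every $z\in D$
$$\int_{|\xi-f(z)|\ge b}\big(|\nabla^kv_\xi(z)|^2+|E_\xi(z)|^2\big)\,d\xi\le\gamma(t)\int_{\C^n}|\nabla^kv_\xi(z)|^2\,d\xi.$$
\end{lemma}

\begin{proof}
Fix $z_0\in D$ and a multi-index $\beta$ with $|\beta|=k$. Put $w_0=f(z_0)$ and
$$e(\xi)=\exp(t\,w_0\cdot\bar\xi-t|\xi|^2/2),\qquad Q(\lambda)=\partial^\beta\big(v\,e^{\lambda\cdot(f-w_0)}\big)(z_0).$$
Then $Q$ is a polynomial of degree at most $k$. Let $\psi$ be a smooth function, and expand it to order $k$ at $w_0$. The terms containing a factor $\overline{w-w_0}$ do not contribute to holomorphic derivatives at $z_0$. Hence
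\begin{equation}\label{formula}
\partial^\beta\big((\psi\circ f)\,v_\xi\big)(z_0)=e(\xi)\sum_{|\alpha|\le k}\frac1{\alpha!}\,\frac{\partial^\alpha\psi}{\partial w^\alpha}(w_0)\,(\partial^\alpha Q)(t\bar\xi).
\end{equation}
Substitute $\xi=w_0+t^{-1/2}\bar\zeta$, and put $\tilde Q(\zeta)=Q(t\bar w_0+t^{1/2}\zeta)$. Then
$$|e(\xi)|^2=e^{t|w_0|^2}e^{-|\zeta|^2},\qquad(\partial^\alpha Q)(t\bar\xi)=t^{-|\alpha|/2}\,\partial^\alpha\tilde Q(\zeta).$$
All norms on polynomials of degree at most $k$ are equivalent, so
$$\sum_\alpha|\partial^\alpha\tilde Q(\zeta)|^2\le C_k(1+|\zeta|)^{2k}\int_{\C^n}|\tilde Q(y)|^2e^{-|y|^2}\,dy.$$
Apply (\ref{formula}) to $\psi=1$ and to $\psi=1-\chi(\cdot-\xi)$, and sum over $\beta$. We obtain the statement with
$$\gamma(t)=C\int_{|\zeta|\ge b\sqrt t}(1+|\zeta|)^{2k}e^{-|\zeta|^2}\,d\zeta,$$
where $C$ depends only on $n$, $k$ and $\chi$.
\end{proof}

\subsection{Proof of Proposition~\ref{regularity}}
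Fix $k\ge1$ and set
$$I_\varepsilon=\int_{\C^n}\|\nabla^kv_\xi\|_\varepsilon^2\,d\xi.$$
This is finite by (\ref{cauchy}) and (\ref{fock}). We show that, for a suitable $t$, it stays bounded as $\varepsilon\to0$.

{\it Step 1: choice of the covering.} Fix a finite subset of the unit ball of $\C^{n-1}$ on which no nonzero holomorphic polynomial of degree at most $k$ vanishes identically. After unitary changes of coordinates, it provides at each $q\in\partial D$ a finite set $\mathcal N_q$ of adapted vectors such that, for every smooth function $F$,
\begin{equation}\label{directions}
c_k|\nabla^kF|^2\le\sum_{\nu\in\mathcal N_q}|N^kF|^2\le C_k|\nabla^kF|^2.
\end{equation}

Let $r>0$ be small and let $q'\in\partial D'$. The set $C(f^{-1},q')$ is compact and totally disconnected. So it splits into finitely many disjoint compact pieces of diameter less than $r/2$. Choose disjoint open neighborhoods $O_j\subset B(q_j,r)$ of these pieces, with $q_j\in\partial D$. Choose $\theta_j\in\CC_0^\infty(O_j)$, with $0\le\theta_j\le1$, equal to $1$ near the $j$-th piece. If $U$ is a small enough ball centered at $q'$, then $f^{-1}(U)\subset\bigcup_j\{\theta_j=1\}$. The sets $V_j=O_j\cap f^{-1}(U)$ are then open and closed in $f^{-1}(U)$, and $\theta_j=1$ on $V_j$.

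Finitely many such balls $U$ cover $\partial D'$. Choose $b>0$ such that, for each $\xi$ in the compact set $\Sigma=\{\dist(\cdot,\partial D')\le2b\}$, the ball $B(\xi,2b)$ lies in one of them. Fix $\chi$ as above. Take $\varepsilon_0$ as in the proof of Proposition~\ref{coercive}, valid for the finitely many functions $\theta_j$. None of these choices depends on $t$.

{\it Step 2: the local estimate.} Let $\xi\in\Sigma$, with $B(\xi,2b)\subset U$. Fix $j$ and $\nu\in\mathcal N_{q_j}$, and let $\omega$ be given by (\ref{omega}). Put
$$X=N^kv_\xi,\qquad Y=N^k\big((1-\chi(f-\xi))v_\xi\big),\qquad G=\theta_j\,\chi(f-\xi)\,v_\xi.$$
By (\ref{cauchy}) and the Cauchy estimates for the bounded map $f$, both $\delta^kX$ and $\delta^kY$ are in $L^2(D)$. The function $\theta_j$ is locally constant on $f^{-1}(U)$, which contains the support of $\chi(f-\xi)$ in $D$. Hence
$$N^kG=\theta_j(X-Y).$$
Moreover, $G$ vanishes outside $V_j$. On $V_j$ it equals $(\psi_\xi\circ f)\,v$, where
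$$\psi_\xi(w)=\chi(w-\xi)\exp(t\,w\cdot\bar\xi-t|\xi|^2/2)$$
belongs to $\CC_0^\infty(U)$. Each $\CC^M$ norm of $\psi_\xi$ is bounded uniformly for $\xi\in\Sigma$.

For $0<\sigma\le\varepsilon_0$, the function $a=X(\cdot+2\sigma\nu)$ is holomorphic near $\bar D\cap\supp\theta_j$. On $D\cap\supp\theta_j$ it satisfies $|a|\le C\delta^{-n-k}$, uniformly in $\sigma$ and $\xi\in\Sigma$. Since $N\bar a=0$, integration by parts gives
\begin{equation}\label{parts}
\int_D\theta_j\omega\,(X-Y)\,\bar a=(-1)^k\int_D(N^k\omega)\,G\,\bar a.
\end{equation}
To justify (\ref{parts}), replace $\omega$ by $\kappa(\delta/s)\omega$, with $\kappa$ as in the proof of Lemma~\ref{identity}. The functions $N^k(\kappa(\delta/s)\omega)$ are uniformly bounded, so we may let $s\to0$.

By (\ref{omega}), the modulus of the right side of (\ref{parts}) is at most
$$C\Big|\int_{V_j}(\psi_\xi\circ f)\,v\,\bar a\Big|+C\int_D|G|.$$
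By admissibility, with $L=n+k$, this is bounded independently of $\sigma$ and $\xi\in\Sigma$. So Proposition~\ref{coercive} applies. We sum its conclusion over $\nu$ and $j$, using (\ref{directions}) and the disjointness of the $O_j$. For $\xi\in\Sigma$ and $\varepsilon\le\varepsilon_0$ we obtain
\begin{equation}\label{local}
\begin{split}
\int_{\{|f-\xi|<b\}}W_\varepsilon(\delta)|\nabla^kv_\xi|^2
&\le C_kr\|\nabla^kv_\xi\|_\varepsilon^2\\
&\quad+C_k\|\nabla^kv_\xi\|_\varepsilon\|E_\xi\|_\varepsilon+A.
\end{split}
\end{equation}
Here $A$ may depend on $r$ and $t$, but not on $\xi$ or $\varepsilon$.

{\it Step 3: absorption.} Suppose that $\xi\notin\Sigma$. Then $\{|f-\xi|<b\}$ is empty unless $\xi\in D'$, in which case it lies in the compact set $\{\delta'\circ f\ge b\}$. So the integral of the left side of (\ref{local}) over $\xi\notin\Sigma$ is bounded independently of $\varepsilon$.

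By Lemma~\ref{concentration}, the region $|f(z)-\xi|\ge b$ contributes at most $\gamma(t)I_\varepsilon$ to $I_\varepsilon$, and $\int\|E_\xi\|^2_\varepsilon\,d\xi\le\gamma(t)I_\varepsilon$. Integrating (\ref{local}) over $\Sigma$, we get
$$I_\varepsilon\le\big(\gamma(t)+C_kr+C_k\gamma(t)^{1/2}\big)I_\varepsilon+A',$$
with $A'$ independent of $\varepsilon$. First choose $r$ so that $C_kr\le1/4$. This determines $b$ and $\chi$. Then choose $t$ so that $\gamma(t)+C_k\gamma(t)^{1/2}\le1/4$. Since $I_\varepsilon$ is finite, $I_\varepsilon\le2A'$. By monotone convergence,
\begin{equation}\label{finite}
\int_{\C^n}\int_D\delta^k|\nabla^kv_\xi|^2\,d\xi<\infty.
\end{equation}

{\it Step 4: conclusion.} For a holomorphic polynomial $h$, the reproducing formula of the Fock space gives
$$v\,(h\circ f)=(t/\pi)^n\int_{\C^n}v_\xi\,h(\xi)\,e^{-t|\xi|^2/2}\,d\xi.$$
By (\ref{finite}) and the Cauchy--Schwarz inequality, the function $F=v\,(h\circ f)$ satisfies $\int_D\delta^k|\nabla^kF|^2<\infty$. Hence $|\nabla^kF|\le C\delta^{-n-k/2}$. Integrating along normals, we see that the derivatives of $F$ of order less than $k/2-n$ are bounded. Since $k$ is arbitrary, $F\in A^\infty(D)$. \qed

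\section{Boundary behavior of a proper map and of its inverse}

We return to a proper holomorphic map $f:D\to D'$ with Jacobian determinant $u$.

\subsection{Two admissible pairs}

\begin{lemma}\label{pairs}
$(i)$ The pair $(f,u)$ is admissible.

$(ii)$ If $f$ is smooth on $\bar D$ and $h\in A^\infty(D)$, then $(\mathrm{id}_{D'},f_*h)$ is admissible. Consequently $f_*h\in A^\infty(D')$.
\end{lemma}

\begin{proof}
$(i)$ Let $U,V,L,\psi,a$ be as in the definition. By Lemma~\ref{identity},
$$\Big|\int_V(\psi\circ f)\,u\,\bar a\Big|\le C\|\psi\|_{\CC^M}\int_V(\delta'\circ f)^M|u||a|.$$
For $M$ large, $(\delta'\circ f)^M\le C\delta^L$ by Proposition~\ref{distance}. Since $u\in L^1(D)$, this proves $(i)$.

$(ii)$ Now $V$ is open and closed in $U\cap D'$, and $(\psi\circ f)\,h\in\CC^\infty(\bar D)$. By (\ref{adjoint}) and Lemma~\ref{identity} for the identity map of $D$,
$$\int_V\psi\,(f_*h)\,\bar a=\int_{f^{-1}(V)}\Phi_M\big((\psi\circ f)\,h\big)\,\overline{u\,(a\circ f)}.$$
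The modulus of the integrand on the right is at most $C\|\psi\|_{\CC^M}\,\delta^M|a\circ f|$. For $M$ large, $\delta^M\le C(\delta'\circ f)^L$ by Proposition~\ref{distance}. This proves admissibility. The last assertion follows from Proposition~\ref{regularity} for the identity map of $D'$, whose cluster sets are points.
\end{proof}

\subsection{Dividing by the Jacobian}
With Proposition~\ref{distance} available, the next two lemmas follow the pseudoconvex case \cite{BC82,DF82,BB}.

\begin{lemma}\label{direct}
If $u\,(h\circ f)\in A^\infty(D)$ for every holomorphic polynomial $h$, then $f$ is smooth on $\bar D$.
\end{lemma}

\begin{proof}
By Proposition~\ref{division}, it suffices to show that $u$ is not flat at any $q\in\partial D$. Let $z=q+x\mathbf n_q$, with $x>0$ small. Apply Lemma~\ref{components} with $w=f(z)$ and $s=cx^m\delta'(w)$, where $c$ is a small constant. Since $R'\ge\delta'$, it shows that $f(B(z,x/2))\supset B(w,s)$. Hence $\int_{B(z,x/2)}|u|^2\ge c's^{2n}$. By Proposition~\ref{distance}, this is bounded below by a fixed power of $x$.
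\end{proof}

\begin{lemma}\label{inverse}
If $f_*h\in A^\infty(D')$ for every holomorphic polynomial $h$, then assertion {\rm(b)} of Theorem~\ref{criterion} holds.
\end{lemma}

\begin{proof}
{\it Step 1: determinants.} For a linear form $\ell$, put $x_j=\ell(g_j)$. At regular values, define
$$\Delta_\ell=\prod_ju(g_j)^{-1}\prod_{i<j}(x_i-x_j)^2.$$
For a polynomial $p$ of one variable, Vandermonde's formula gives
$$\det\big(f_*(\ell^{\alpha+\beta}p(\ell))\big)_{0\le\alpha,\beta<m}=\Delta_\ell\prod_jp(x_j).$$
The products $\prod_jp(x_j)$ span the symmetric polynomials in $x_1,\dots,x_m$. Therefore $\Delta_\ell\,S(x_1,\dots,x_m)\in A^\infty(D')$ for every symmetric polynomial $S$. Also, $\Delta_\ell$ is a polynomial in $\ell$ with coefficients in $A^\infty(D')$.

{\it Step 2: order of vanishing.} Fix $q'\in\partial D'$. We claim that some $\Delta_\ell$ is not flat at $q'$. Let $s>0$ be small. Below, $C$ denotes various constants independent of $s$.

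We have $\int_{D'}\sum_j|u(g_j)|^{-2}=\mathrm{vol}(D)$. So there is a regular value $w\in B(q'+s\mathbf n_{q'},s/2)$ whose preimages $z_j=g_j(w)$ satisfy $|u(z_j)|\ge s^C$. By Proposition~\ref{distance}, $\delta(z_j)\ge s^C$. Hence $u$ and the first two derivatives of $f$ are bounded by $s^{-C}$ on $B(z_j,\delta(z_j)/2)$, and $\|f'(z_j)^{-1}\|\le s^{-C}$. It follows that $f$ is injective on a ball of radius $s^C$ about $z_j$. Thus $|z_i-z_j|\ge s^C$ for $i\ne j$.

There is a form $\ell$ of norm one with $|\ell(z_i-z_j)|\ge c|z_i-z_j|$ for all $i,j$, where $c>0$ depends only on $m$ and $n$. So $\sup_{|\ell|=1}|\Delta_\ell(w)|\ge s^C$. The coefficients of $\ell\mapsto\Delta_\ell$ are therefore not all flat at $q'$, which proves the claim.

{\it Step 3: division.} By Step~2, $\Delta_\ell$ is not flat at $q'$ for $\ell$ outside a proper algebraic set. For these $\ell$ and every $d$, Proposition~\ref{division} shows that $\sum_j\ell(g_j)^d$ is smooth near $q'$. The corresponding powers $\ell^d$ span the homogeneous polynomials of degree $d$. This gives (b).
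\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{criterion}]
(a)$\Rightarrow$(b). This follows from Lemmas~\ref{pairs}$(ii)$ and~\ref{inverse}.

(b)$\Rightarrow$(c). Let $\ell$ be a coordinate function. By Newton's identities, the coefficients of $\Pi(w,T)=\prod_j(T-\ell(g_j(w)))$ extend continuously to $\bar D'$. If $z\in C(f^{-1},q')$, then $\ell(z)$ is a root of the monic polynomial $\Pi(q',\cdot)$. So the cluster set is finite.

(c)$\Rightarrow$(d). This is obvious.

(d)$\Rightarrow$(a). By Lemma~\ref{pairs}$(i)$ and Proposition~\ref{regularity}, $u\,(h\circ f)\in A^\infty(D)$ for every holomorphic polynomial $h$. Lemma~\ref{direct} then gives (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $h$ be a holomorphic polynomial and let $L\ge1$.

Assume first that $D$ satisfies Condition~R. By Lemma~\ref{identity},
$$u\,(h\circ f)=P\phi,\qquad\phi=u\,((\Phi_Mh)\circ f).$$
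By Proposition~\ref{distance}, $\delta^{-L}\phi\in L^2(D)$ for $M$ large. Lemmas~\ref{condR} and~\ref{direct} give assertion (a) of Theorem~\ref{criterion}.

Assume now that $D'$ satisfies Condition~R. By (\ref{adjoint}) and Lemma~\ref{identity} for the identity map of $D$,
$$f_*h=P'\phi,\qquad\phi=f_*(\Phi_Mh).$$
By Proposition~\ref{distance}, the function $\delta'^{-L}\phi=f_*\big((\delta'\circ f)^{-L}\Phi_Mh\big)$ is in $L^2(D')$ for $M$ large. Lemmas~\ref{condR} and~\ref{inverse} give assertion (b) of Theorem~\ref{criterion}.

In both cases, Theorem~\ref{criterion} shows that $f$ is smooth on $\bar D$ and that its boundary fibers $C(f^{-1},q')$ are finite. If $f$ is biholomorphic, the same applies to $f^{-1}$, so $f$ is a diffeomorphism of the closures.

Finally, let $D$ satisfy Condition~R and let $\psi\in\CC^\infty(\bar D')$. Since $f$ is smooth on $\bar D$, the function $v=P(u\,(\psi\circ f))$ belongs to $A^\infty(D)$. For $a\in A^2(D')$, formula (\ref{adjoint}) gives
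$$\int_{D'}(f_*v)\,\bar a=\int_Du\,(\psi\circ f)\,\overline{u\,(a\circ f)}=m\int_{D'}\psi\,\bar a.$$
Thus $P'\psi=m^{-1}f_*v$, which belongs to $A^\infty(D')$ by Lemma~\ref{pairs}$(ii)$. So $D'$ satisfies Condition~R.
\end{proof}

\section{Appendix: the division theorem}

We prove Proposition~\ref{division}. For $e\in\C^n$ we write $\partial_e=\sum e_j\partial/\partial z_j$.

{\it Step 1: a minimum modulus estimate.} Since $v$ is not flat at $q$, there are a unit vector $e$, an integer $p\ge0$ and a neighborhood $U$ of $q$ such that $|\partial_e^pv|\ge c>0$ on $U\cap D$. Let $z\in U\cap D$, with $\delta=\delta(z)$ small. Let $T$ be the Taylor polynomial of degree $p$ of $\zeta\mapsto v(z+\zeta e)$.

There is $\rho\in[\delta/4,\delta/2]$ at distance at least $\delta/(8p+8)$ from the moduli of all roots of $T$. On the circle $|\zeta|=\rho$ we have $|T|\ge c'\delta^p$, while the Taylor remainder is $O(\delta^{p+1})$. Hence
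\begin{equation}\label{minimum}
|v(z+\zeta e)|\ge c''\delta(z)^p\qquad\text{for }|\zeta|=\rho.
\end{equation}

Let $\mathcal S$ be the algebra of holomorphic functions $G$ on $D$ such that $\delta^sG$ is bounded on $U_1\cap D$ for every $s>0$ and every $U_1\Subset U$. Suppose that $G$ is holomorphic and that $vG^i\in\mathcal S$ for all $i\ge1$. By (\ref{minimum}) and the maximum principle, $|G|^i\le C_i\delta^{-p-1}$ on $U_1\cap D$. Since $i$ is arbitrary, $G\in\mathcal S$.

{\it Step 2: induction on the order.} We have $F\in\mathcal S$. Let $j\ge1$, and assume that all derivatives of $F$ of order less than $j$ belong to $\mathcal S$. Fix $a\in\C^n$, and let $S_z$ be the Taylor polynomial of degree $j-1$ of $\zeta\mapsto F(z+\zeta a)$. The coefficient of $\zeta^{ij}$ in
$$v(z+\zeta a)\,\big(F(z+\zeta a)-S_z(\zeta)\big)^i$$
is $v(z)\,(\partial_a^jF(z)/j!)^i$. By the binomial formula, this coefficient is also a polynomial in the coefficients of $S_z$ and in derivatives of the functions $vF^l\in A^\infty(D)$, $0\le l\le i$. So it belongs to $\mathcal S$. By Step~1, $\partial_a^jF\in\mathcal S$. Since $a$ is arbitrary, all derivatives of $F$ of order $j$ belong to $\mathcal S$.

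Thus every derivative of $F$ is $O(\delta^{-1/2})$ on a fixed neighborhood of $q$ in $D$. Integrating along normals, we see that every derivative is bounded on a smaller fixed neighborhood. Hence $F$ is smooth up to the boundary near $q$. \qed

\end{document}
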